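\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Mreg}{\mathcal{M}_{\mathrm{reg}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[The Allen--Cahn equation through singularities]{The convergence rate of the Allen--Cahn equation through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

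\begin{document}

\begin{abstract}
We prove that the zero set of the Allen--Cahn equation approximates mean curvature flow to second order in the interface width, even after the flow has passed through singularities. The result holds for all flows with cylindrical singularities, in particular for mean-convex hypersurfaces in any dimension and for generic surfaces in $\R^3$. We also identify the leading error term at all times, which shows that the order is optimal. The proof treats the diffuse interface as a flow with surgery and traps it between variable time translates of the level set flow. It is based on a hybrid barrier, which is a weak supersolution near the singular set and a classical one elsewhere, and on a new Lyapunov function for the curvature scale.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Allen--Cahn equation is the standard diffuse model for mean curvature flow. Given a smooth compact domain $K_0\subset\R^{n+1}$, with signed distance function $d_0$ (positive inside), one considers the bounded solution $u^\eps$ of
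\begin{equation}\label{eq_AC}
\partial_t u=\Delta u-\frac{2}{\eps^2}(u^3-u),\qquad u(\cdot,0)=\tanh(d_0/\eps),
\end{equation}
and uses its zero set $\mathcal{Z}^\eps\subset\R^{n+1}\times[0,\infty)$ as a substitute for the flow of $\partial K_0$. The main attraction of this model, in theory and in computations, is that $u^\eps$ stays smooth when the interface changes its topology.\\

Up to the first singular time the accuracy of the model is well understood. Convergence with a rate was established by de Mottoni--Schatzman \cite{dMS} and Chen \cite{Chen}, see also Fischer--Laux--Simon \cite{FLS}. Bellettini--Paolini \cite{BP} showed that the interface error is $O(\eps^2|\log\eps|^2)$, and for the double obstacle potential Nochetto--Paolini--Verdi \cite{NPV} obtained $O(\eps^2)$. In other words, the interface is located far more accurately than its width $\eps$ would suggest. However, all these estimates depend on curvature bounds for the limit flow, and break down at its first singularity.\\

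Past singularities, Evans--Soner--Souganidis \cite{ESS} proved convergence to the level set flow and Ilmanen \cite{Ilmanen} proved convergence to a Brakke flow. The rates that we are aware of in this regime are at best of first order, see Nochetto--Verdi \cite{NV1,NV2}, who obtained a linear rate at regular points for the double obstacle potential. To our knowledge it has been an open problem whether second order accuracy survives a topological change, even a single neckpinch. The difficulty is that near a singularity the relative error in the velocity is of order one, and that errors are committed at all scales between $\eps$ and $1$.\\

In the present paper we solve this problem for all flows with cylindrical singularities (see Definition \ref{def_cyl}). This class contains the flow of every mean-convex hypersurface \cite{White_size,White_nature,HK}, of every embedded two-sphere in $\R^3$ \cite{Brendle,BK_mult}, and of generic closed surfaces in $\R^3$ \cite{CCMS,CCS,BK_mult}. The singularities need not be isolated or nondegenerate. Denoting the space-time track of the flow by $\M$, and setting $|H|=\infty$ at singular points, we put
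\begin{equation}
e_\eps(X):=\eps^2\log\big(2+\min\{|H(X)|,\eps^{-1}\}\big)\qquad (X\in\M).
\end{equation}
Distances in space-time are Euclidean.

\begin{theorem}[quadratic convergence through singularities]\label{thm_main}
Suppose that the flow $\M$ of $\partial K_0$ has cylindrical singularities. Then there is a constant $C=C(K_0)<\infty$, such that for all sufficiently small $\eps>0$:
\begin{enumerate}[(a)]
\item every point of $\mathcal{Z}^\eps$ lies within distance $Ce_\eps(X)$ of some $X\in\M$;
\item every $X\in\M$ lies within distance $Ce_\eps(X)$ of some point of $\mathcal{Z}^\eps$.
\end{enumerate}
In particular, $d_{\mathrm{H}}(\mathcal{Z}^\eps,\M)\leq C\eps^2|\log\eps|$. Moreover, at every regular time $t$ before extinction the time slices satisfy
\begin{equation}\label{eq_slices}
d_{\mathrm{H}}(Z^\eps_t,M_t)\leq C(K_0,t)\,\eps^2\qquad\textrm{as } \eps\to 0.
\end{equation}
\end{theorem}

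Thus, singularities do not cause any lasting loss of accuracy, not even by a logarithm. In fact, we can compute the error. Let $\nu$ be the inward unit normal, let $J=\partial_t-\Delta_{M_t}-|A|^2$ be the Jacobi operator on the regular part $\Mreg$, and let $\kappa=(\pi^2-6)/12$.

\begin{theorem}[leading error term]\label{thm_error}
Under the same assumption, there is a unique smooth function $h_\ast$ on $\Mreg$ such that
\begin{equation}\label{eq_hstar}
Jh_\ast=-\kappa\tr A^3,\qquad h_\ast|_{t=0}=0,\qquad \sup_{\Mreg}\frac{|h_\ast|}{(1+|H|)\log(2+|H|)}<\infty.
\end{equation}
For every compact subset of $\Mreg$ there is an $s_0>0$ such that for small $\eps$ and all $(y,t)$ in this subset the function $s\mapsto u^\eps(y-s\nu,t)$ has a zero in $(-s_0,s_0)$, and all such zeros satisfy
\begin{equation}
s=\eps^2h_\ast(y,t)+o(\eps^2),
\end{equation}
uniformly in $(y,t)$.
\end{theorem}

Since every closed hypersurface has a point with $\tr A^3>0$, the function $h_\ast$ never vanishes identically. Hence, the order $\eps^2$ is optimal for every initial condition. The weight in Theorem \ref{thm_main} is optimal as well. Indeed, for the unit ball we have $h_\ast=\frac{\kappa}{n}H\log(n/H)$, so the diffuse interface passes through a point $x$ with $0<|x|<1$ at time
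\begin{equation}
\frac{1-|x|^2}{2n}-\frac{\kappa}{n}\,\eps^2\log\frac{1}{|x|}+o(\eps^2).
\end{equation}
Therefore, $\log|H|$ cannot be replaced by any function of slower growth.\\

Our approach comes from Haslhofer's construction of mean curvature flow with surgery \cite{Haslhofer}. His idea is to dispense with a priori estimates for the approximating flow. Instead, refining an argument of Head and Lauer, he traps it between the level set flow and a time translate, using that balls much larger than the surgery scale are unaffected by surgeries. He then exploits the known structure of the level set flow, and handles the surgery regions and their complement in a hybrid way, one smoothly and the other weakly. We view \eqref{eq_AC} as a flow that performs its own surgeries at scale $\eps$, and follow the same strategy. In particular, we use no estimate for $u^\eps$ other than $|u^\eps|\leq 1$. For us the roles of the two regions are reversed: we argue weakly where the surgeries happen and smoothly elsewhere.

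There is, however, an essential difference. A flow with surgery solves the equation exactly outside the surgery regions, while the diffuse interface has a velocity error of size $\eps^2|A|^3$ everywhere. Constant time translates cannot absorb this error, so we have to translate by an amount that depends on the point. Our main geometric result (Theorem \ref{thm_lyap}) provides a function $\psi$ near the singular set with
\begin{equation}\label{eq_intro_psi}
\psi=\log|H|+O(1),\qquad J(|H|\psi)\geq c|H|^3.
\end{equation}
The function $\log|H|$ itself produces the expression $|A|^2-|\nabla\log|H||^2$, which has no evident sign. We obtain $\psi$ from a Gaussian average over the future of the flow, using that the arrival time is almost concave near singularities.

Translating in time by a multiple of $\eps^2\psi$ gives a flow that lags behind mean curvature flow by a definite multiple of $\eps^2|H|^3$. From it we build a hybrid barrier for \eqref{eq_AC} (Theorem \ref{thm_barrier}). Where the curvature is small compared to a suitable multiple of $1/\eps$, the barrier is given by the classical matched expansion, as in \cite{dMS,BP,NPV}. In the remaining region, where no expansion is available, it is a function of the distance to the translated flow, and we only check the inequality in the sense of support functions, in the spirit of \cite{ESS}. Both theorems then follow from the maximum principle.

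We also borrow from Hershkovits--White \cite{HW} the device of combining time translations near singularities with normal displacements elsewhere. Finally, the way we use a power of $e^\psi$ to show that the singular set has no influence on $h_\ast$ is modelled on the weighted maximum principle of Bamler--Kleiner for the Ricci flow \cite{BK_Ricci}.

\bigskip

\section{Definitions and basic properties}

This section fixes the class of flows and collects what we need to know about them.\\

Let $\K\subset\R^{n+1}\times[0,\infty)$ be the space-time track of the level set flow of $K_0$, and let $\M$ be its relative boundary, with time slices $M_t$. The set $\M$ is compact. It is the support of a unit-regular integral Brakke flow \cite{HW}, and in particular avoids smooth flows. A point of $\M$ is \emph{regular} if in a space-time neighborhood $\K$ is a smooth family of domains whose boundaries move by mean curvature. We write $\Mreg$ for the regular set and $\Sing$ for its complement in $\M$. Our sign convention is that the velocity is $H\nu$, so balls have $H>0$. On $\Mreg$ the symbol $\partial_t$ denotes the derivative in normal direction.

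\begin{definition}[cylindrical singularities]\label{def_cyl}
We say that $\M$ has \emph{cylindrical singularities} if all tangent flows at points of $\Sing$ are round shrinking cylinders $\R^{n-j}\times S^j$, where $1\leq j\leq n$, with multiplicity one.
\end{definition}

The following structure theorem is due to White \cite{White_size,White_nature} and Haslhofer--Kleiner \cite{HK} for mean-convex flows, to Choi--Haslhofer--Hershkovits \cite{CHH} for $n=2$, and to Bamler--Lai \cite{BL} in general.

\begin{theorem}[mean-convex and canonical neighborhoods]\label{thm_nbd}
Suppose that $\M$ has cylindrical singularities, and let $X_0\in\Sing$.
\begin{enumerate}[(a)]
\item There are a neighborhood $\Omega\times I$ of $X_0$ and a continuous function $T:\Omega\to I$, such that in $\Omega\times I$ either $\K=\{t\leq T(x)\}$ and $H>0$ at all regular points, or $\K=\{t\geq T(x)\}$ and $H<0$ at all regular points.
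\item If $X_i\to X_0$ are regular points, then $|H(X_i)|\to\infty$. Moreover, after translating $X_i$ to the origin and parabolically rescaling by $|H(X_i)|$, a subsequence converges, smoothly near the origin, to a convex ancient flow.
\end{enumerate}
\end{theorem}

We call $T$ a local arrival time. We will also use Wang's theorem that the arrival time of a complete convex ancient flow is a concave function \cite[Section 4]{Wang}. The next proposition is essentially known, cf. \cite{CM,BSW}.

\begin{proposition}[basic properties]\label{prop_basic}
After shrinking $\Omega$ we have $T\in C^{1,1}(\Omega)$. The function $\rho:=|\nabla T|$ vanishes at singular points and equals $1/|H|$ at regular points. On $\{\rho>0\}$ we have
\begin{equation}\label{eq_arrival}
F(T):=\Delta T-\frac{D^2T(\nabla T,\nabla T)}{|\nabla T|^2}=-1,\qquad |D^jT|\leq C_j\rho^{2-j}\quad (j\geq 1).
\end{equation}
Moreover, for every $\eta>0$ there is a $\bar\rho>0$ such that
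\begin{equation}\label{eq_concave}
D^2T\leq\eta\,\mathrm{Id}\qquad\textrm{almost everywhere on }\{\rho\leq\bar\rho\}.
\end{equation}
\end{proposition}

\begin{proof}
At regular points $T$ is smooth, $|\nabla T|=1/|H|$, and $F(T)=-1$ is the equation of the flow. In Theorem \ref{thm_nbd}(b) the rescaled arrival times converge smoothly near the origin to a concave function. Arguing by contradiction, this gives the bounds in \eqref{eq_arrival} and \eqref{eq_concave} at regular points.

At a singular point $x_0$ we have $|T(x)-T(x_0)|=O(|x-x_0|^2)$. Indeed, otherwise rescaling by $|T(x_i)-T(x_0)|^{-1/2}$ along a suitable sequence $x_i\to x_0$ would produce a tangent flow that contains one of the space-time points $(0,\pm1)$. Hence, $\nabla T(x_0)=0$. Thus, $\nabla T$ is continuous, and has bounded derivative wherever it is nonzero. It follows that $\nabla T$ is Lipschitz, and consequently that $D^2T=0$ almost everywhere on $\{\nabla T=0\}$.
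\end{proof}

\begin{convention}\label{conv}
We set $\rho:=\min\{1,1/|H|\}$ on $\M$. We fix $\rho_0<1$ so small that $\N:=\{\rho<\rho_0\}\subset\M$ does not meet $\{t=0\}$ and is covered, with room to spare, by finitely many of the above neighborhoods. We will decrease $\rho_0$ once more in Theorem \ref{thm_lyap}. Functions on $\N$ are locally viewed as functions of $x$, via $x\mapsto(x,T(x))$. Note that $\sgn H$ extends to a locally constant function on $\N$. The letters $c>0$ and $C<\infty$ denote constants that depend only on $\M$, unless stated otherwise. Finally, $\chi:\R\to[0,1]$ is a smooth nonincreasing function with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.
\end{convention}

Writing $\nabla^\top$ for the component of the gradient orthogonal to $\nabla T$, the linearization of $F$ at $T$ is
\begin{equation}
\Lin\varphi=\Delta\varphi-\rho^{-2}D^2\varphi(\nabla T,\nabla T)-2\rho^{-1}\langle\nabla^\top\rho,\nabla^\top\varphi\rangle.
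\end{equation}
In terms of the flow this reads $\Lin\varphi=(\Delta_{M_t}-\partial_t)\varphi+2\langle\nabla^\top\log|H|,\nabla^\top\varphi\rangle$. Since $JH=0$, we get
\begin{equation}\label{eq_JL}
J(|H|\varphi)=-|H|\Lin\varphi.
\end{equation}
We have the chain rule $\Lin\Phi(\varphi)=\Phi'(\varphi)\Lin\varphi+\Phi''(\varphi)|\nabla^\top\varphi|^2$. Moreover, \eqref{eq_arrival} and \eqref{eq_JL} with $\varphi=\rho$ give
\begin{equation}\label{eq_Lrho}
\Lin T=-1,\qquad \Lin\rho=|A|^2\rho\geq\frac{1}{n\rho}.
\end{equation}

\bigskip

Turning to the Allen--Cahn equation, we set $f(u)=2(u^3-u)$ and
\begin{equation}
P[u]:=\eps^2(\partial_tu-\Delta u)+f(u).
\end{equation}
The profile $q(\xi)=\tanh\xi$ satisfies $q''=f(q)$ and $f'(q)=4-6q'$, and the constant from the introduction is $\kappa=\int\xi^2q'^2/\int q'^2$.

\begin{lemma}[correctors]\label{lem_corr}
There are smooth functions $p_2,p_3:\R\to\R$ with $p_2(0)=p_3(0)=0$ and
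\begin{equation}
-p_2''+f'(q)p_2=-\xi q',\qquad -p_3''+f'(q)p_3=-(\xi^2-\kappa)q',
\end{equation}
which together with their first two derivatives are bounded by $C(1+|\xi|)^3q'(\xi)$.
\end{lemma}

\begin{proof}
Let $m=\xi$ or $m=\xi^2-\kappa$, respectively. Substituting $p=q'B$, the equation becomes $(q'^2B')'=mq'^2$. We take $B'=q'^{-2}\int_{-\infty}^\xi mq'^2$ and $B(0)=0$. Since $\int_\R mq'^2=0$, we have $|B'|+|B''|\leq C(1+\xi^2)$, and the bounds follow.
\end{proof}

\bigskip

\section{A Lyapunov function for the curvature scale}

Our aim in this section is to construct the function $\psi$ from \eqref{eq_intro_psi}, and to use it to solve the Jacobi equation across the singular set.

\begin{theorem}[Lyapunov function]\label{thm_lyap}
After decreasing $\rho_0$, there is a smooth function $\psi\geq 1$ on $\N\setminus\Sing$ such that
\begin{equation}
|\psi-\log(1/\rho)|\leq C,\qquad |D^j\psi|\leq C_j\rho^{-j}\quad(j\geq1),\qquad \Lin\psi\leq-c\rho^{-2}.
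\end{equation}
\end{theorem}

\begin{proof}
We work with a local arrival time $T:\Omega\to I$. Fixing $y\in\Omega$, we regard all quantities as functions of $x\in\{\rho>0\}$. Let $R:=(|x-y|^2+\rho^2)^{1/2}$. By \eqref{eq_arrival} we have $|D^j\rho|+|D^jR|\leq C_j\rho^{1-j}$ for $j\geq1$, and hence $|\Lin R|\leq C'/\rho$ for some constant $C'$. Set
\begin{equation}
N:=R-nC'\rho,\qquad Q:=N^2+\rho^2.
\end{equation}
Then $cR^2\leq Q\leq CR^2$. Thanks to \eqref{eq_Lrho} we have $-C/\rho\leq\Lin N\leq0$. Since $N\geq-C\rho$, this gives $N\Lin N\leq C$. Consequently,
\begin{equation}
\Lin Q=2N\Lin N+2|\nabla^\top N|^2+2\rho\Lin\rho+2|\nabla^\top\rho|^2\leq C''
\end{equation}
for some constant $C''>0$. Now, let $s:=T(y)-T(x)$, and define
\begin{equation}
E_y:=s\exp\left(-\frac{Q}{2C''s}\right)\quad\textrm{if }s>0,\qquad E_y:=0\quad\textrm{if }s\leq0.
\end{equation}
This is a smooth function of $x$, because $Q>0$. Since $\nabla^\top s=0$ and $\Lin s=1$, where $s>0$ we obtain
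\begin{equation}\label{eq_logE}
\Lin\log E_y=\frac1s-\frac{\Lin Q}{2C''s}+\frac{Q}{2C''s^2}\geq\frac1{2s}.
\end{equation}
For a large constant $\Gamma\geq2$, to be chosen below, we consider the average
\begin{equation}
G(x):=\int\chi_y E_y\,dy,\qquad\textrm{where }\chi_y:=\chi\Big(\frac{R}{\Gamma\rho}\Big).
\end{equation}
It only involves the values of $T$ in $B(x,2\Gamma\rho)$. Hence, if $\rho_0$ is small enough depending on $\Gamma$, then $G$ is a well defined function on $\N\setminus\Sing$.

\begin{claim}[kernel bounds]\label{claim_kernel}
If $\rho_0$ is small enough depending on $\Gamma$, then with constants independent of $\Gamma$ we have
\begin{equation}\label{eq_kernel}
|D^jE_y|\leq C_j\rho^{2-j}e^{-cR/\rho}\qquad (j\geq0,\; R\leq2\Gamma\rho).
\end{equation}
Moreover, for all $y$ in a ball of radius $c\rho$ we have $R\leq2\rho$ and $c\rho^2\leq E_y\leq s\leq C\rho^2$.
\end{claim}

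\begin{proof}[Proof of Claim \ref{claim_kernel}]
On $B(x,2\Gamma\rho)$ we have $|\nabla T|\leq C\Gamma\rho_0$, so by \eqref{eq_concave} we can arrange that $D^2T\leq\Gamma^{-1}\mathrm{Id}$ almost everywhere on this ball. Thus,
\begin{equation}\label{eq_linear}
s\leq\rho|x-y|+\frac{|x-y|^2}{2\Gamma}\leq2\rho R.
\end{equation}
By scaling we may assume that $\rho(x)=1$. For $s>0$ we then have $Q/s\geq cR$ and $Q/s\geq1/s$. Each derivative of $E_y$ is bounded by a polynomial in $R$ and $1/s$ times $\exp(-Q/(2C''s))$, and hence by $C_j\exp(-Q/(4C''s))$. This gives \eqref{eq_kernel}. The last assertion holds on the ball $B(x+c\nabla T(x),c\rho/2)$ for small $c$, since $|D^2T|\leq C$.
\end{proof}

By Claim \ref{claim_kernel} (kernel bounds), again with constants independent of $\Gamma$, we have
\begin{equation}
G\geq c\rho^{n+3},\qquad |D^jG|\leq C_j\rho^{n+3-j}\quad(j\geq0),\qquad \int_{\{s>0\}}\frac{\chi_yE_y}{2s}\,dy\geq c\rho^{n+1}.
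\end{equation}
The derivatives of $\chi_y$ satisfy $|D^j\chi_y|\leq C_j\rho^{-j}$, and are supported where $R\geq\Gamma\rho$. Together with \eqref{eq_logE} and \eqref{eq_kernel}, integrating over $\{s>0\}$, this yields
\begin{align}
\nabla^\top G&=\int\chi_yE_y\nabla^\top\log E_y\,dy+O(e^{-c\Gamma}\rho^{n+2}),\\
\Lin G&\geq\int\chi_yE_y\Big(\frac1{2s}+|\nabla^\top\log E_y|^2\Big)\,dy-Ce^{-c\Gamma}\rho^{n+1}.
\end{align}
Applying the Cauchy--Schwarz inequality to the first integral, we infer that
\begin{equation}
\Lin\log G=\frac{\Lin G}{G}-\frac{|\nabla^\top G|^2}{G^2}\geq(c-Ce^{-c\Gamma})\rho^{-2}.
\end{equation}
We fix $\Gamma$ so large that the right hand side is positive, and then fix $\rho_0$. The function $\psi:=-\frac1{n+3}\log G$ has all the asserted properties.
\end{proof}

\begin{corollary}[global supersolutions]\label{cor_super}
For every sufficiently large $\Theta<\infty$ there is a smooth function $h^+\geq1$ on $\Mreg$ such that
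\begin{equation}
Jh^+>\kappa|\tr A^3|,\qquad h^+=|H|(\Theta\psi+Be^{Bt})\;\textrm{ near }\Sing,
\end{equation}
for some $B\geq1$. Moreover, there are $\gamma>0$ and a smooth function $h^\sharp\geq1$ on $\Mreg$ such that $Jh^\sharp>0$, and $h^\sharp\geq c|H|^{1+\gamma}$ near $\Sing$.
\end{corollary}

\begin{proof}
Let $\hat\chi:=\chi(4\rho/\rho_0)$ and $h_0:=\hat\chi|H|+1-\hat\chi\geq1$. For $\varphi=\Theta\psi$ or $\varphi=e^{\gamma\psi}$, respectively, consider
\begin{equation}
h:=\hat\chi|H|\varphi+Be^{Bt}h_0.
\end{equation}
On $\{\rho<\rho_0/4\}$ we have $Jh>-|H|\Lin\varphi$ by \eqref{eq_JL}. In the first case this is at least $c\Theta\rho^{-3}$, which exceeds $\kappa|\tr A^3|$ for large $\Theta$. In the second case it is positive for small $\gamma$, since $\Lin e^{\gamma\psi}=\gamma e^{\gamma\psi}(\Lin\psi+\gamma|\nabla^\top\psi|^2)$. On the compact set $\{\rho\geq\rho_0/4\}$ the desired inequalities hold for large $B$, since $J(e^{Bt}h_0)=e^{Bt}(Bh_0+Jh_0)$.
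\end{proof}

\begin{proposition}[Jacobi equation through singularities]\label{prop_hstar}
The problem \eqref{eq_hstar} has a unique solution $h_\ast$.
\end{proposition}

\begin{proof}
The functions $-h^+$ and $h^+$ are a subsolution and a supersolution. On a short initial interval $[0,t_1]$ the flow is smooth, and for large $C$ the function $Cte^{Ct}$ is a supersolution there that exceeds $h^+$ at time $t_1$. Hence, we can replace $h^+$ by $\min\{h^+,Cte^{Ct}\}$ on this interval, and similarly for $-h^+$. Perron's method on $\Mreg$ now gives a solution between these barriers. It vanishes at $t=0$ and has the required growth.

Let $v$ be the difference of two solutions, and let $\eta>0$. The function $v-\eta h^\sharp$ is negative at $t=0$ and near $\Sing$. If it had a zero, then it would have a first one, at which $J(v-\eta h^\sharp)\geq0$. This contradicts $Jh^\sharp>0$. Sending $\eta\to0$ gives $v\leq0$, and by symmetry $v=0$.
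\end{proof}

\bigskip

\section{Hybrid barriers}

Here we convert supersolutions of the Jacobi equation into supersolutions of the Allen--Cahn equation. The construction involves a large constant $\Lambda=\Lambda(\M)$ and the three scales
\begin{equation}
\delta:=\Lambda\eps,\qquad r_\flat:=\Lambda^5\eps,\qquad r_\sharp:=\Lambda^6\eps.
\end{equation}
The set $\{\rho<r_\sharp\}$ will play the role of the surgery region.

\begin{definition}[admissible function]\label{def_adm}
A smooth function $h$ on $\Mreg$ is \emph{admissible} if:
\begin{enumerate}[(a)]
\item $Jh+\kappa\tr A^3>0$, and $h>0$ at $t=0$;
\item $h=|H|(\Lambda^9\psi+\varphi_0(t))$ near $\Sing$, for a smooth function $\varphi_0$ with $\varphi_0'>0$.
\end{enumerate}
\end{definition}

For example, the function $h^+$ from Corollary \ref{cor_super} (global supersolutions) with $\Theta=\Lambda^9$ is admissible. We fix an admissible function $h$. Throughout this section the constants $c$ and $C$ are independent of $\Lambda$, $h$ and $\eps$, while the constants implicit in $O_h(\cdot)$ may depend on $\Lambda$ and $h$. We always assume that $\eps$ is small depending on $\Lambda$ and $h$.

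\subsection{Variable time translation}
We want to push $\M$ outwards by $\eps^2h$. Near $\Sing$ this has to be done by a translation in time. Choose a cutoff function $\chi_0:\M\to[0,1]$, which is smooth on $\Mreg$, equals $1$ near $\Sing$, and is supported in a part of $\N$ where Definition \ref{def_adm}(b) holds and $\rho^2\varphi_0'\leq1$. We call the interior of $\{\chi_0=1\}$ the \emph{high curvature region}. Its complement, the \emph{low curvature region}, is a compact subset of $\Mreg$ that does not depend on $\eps$.

Let $\Psi$ be a smooth nondecreasing concave function, with derivatives bounded independently of $\eps$ and $\Lambda$, which is the identity on $(-\infty,\log(1/r_\flat)]$ and is constant on $[\log(1/r_\flat)+1,\infty)$. Then $\Psi(\psi)$ is constant for $\rho\leq cr_\flat$ and equals $\psi$ for $\rho\geq Cr_\flat$. We set
\begin{equation}
\varphi:=\Lambda^9\Psi(\psi)+\varphi_0(t),\qquad \tau:=\eps^2\sgn(H)\chi_0\varphi,
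\end{equation}
and
\begin{equation}
\widetilde\M:=\big\{(x,t+\tau(x,t))\,:\,(x,t)\in\M\big\}.
\end{equation}
Note that
\begin{equation}\label{eq_tau}
|\tau(X)|=O_h(e_\eps(X)).
\end{equation}
Thus, $\widetilde\M$ bounds a region $\widetilde\K$, which is obtained from $\K$ by replacing the local arrival times by $\tilde T=T+\tau$. We transport $\rho$, $h$, $\chi_0$, and the notions of regular point and high and low curvature region, from $\M$ to $\widetilde\M$. At regular points of $\widetilde\M$ we define the \emph{lag}
\begin{equation}
\mu:=\tilde H-\tilde V,
\end{equation}
where $\tilde H$ is the mean curvature and $\tilde V$ is the inward normal velocity of the time slices $\tilde M_t$.

\begin{lemma}[translated flow]\label{lem_shift}
The family $\widetilde\M$ has the following properties:
\begin{enumerate}[(a)]
\item In the two-sided parabolic ball of radius $c\rho(Y)$ around any regular point $Y$ it is a single smooth sheet, with uniform bounds of all orders at scale $\rho(Y)$. Near any singular point it is a reparametrization of $\M$ in time.
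\item In the high curvature region we have $|\tilde A|\geq c/\rho$ and $0\leq\mu\leq C\Lambda^9\eps^2\rho^{-3}$. If in addition $\rho\geq Cr_\flat$, then $\mu\geq c\Lambda^9\eps^2\rho^{-3}$.
\item On any fixed compact subset of $\Mreg$, the hypersurface $\tilde M_t$ is an outward normal graph over $M_t$ of height $\eps^2\chi_0h+O_h(\eps^4)$, and $\mu=\eps^2J(\chi_0h)+O_h(\eps^4)$. Here the constants also depend on the subset.
\end{enumerate}
\end{lemma}

\begin{proof}
On a fixed compact subset of $\Mreg$ we have $\tau=\eps^2\chi_0h/H$ for small $\eps$. This is $\eps^2$ times a fixed smooth function, so (c) follows by linearization.

In the high curvature region we have $\tilde T=T\pm\eps^2\varphi$, where $\pm=\sgn H$. Since $\Lambda^9\eps^2=\Lambda^{-1}r_\flat^2$, Theorem \ref{thm_lyap} (Lyapunov function) gives
\begin{equation}\label{eq_small}
\eps^2|D^j\varphi|\leq C_j\Lambda^{-1}\rho^{2-j}\qquad(j\geq1).
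\end{equation}
Hence, $|\nabla\tilde T|$ is comparable to $\rho$, the function $\tilde T$ satisfies the bounds from \eqref{eq_arrival}, and $F(\tilde T)=-1+O(\Lambda^{-1})$. In particular, $|\tilde H|\geq c/\rho$. For $\rho\leq cr_\flat$ the function $\tilde T$ is a smooth function of $T$ with positive derivative. This proves (a).

For either sign of $H$, the lag is $\mu=\mp(F(\tilde T)+1)/|\nabla\tilde T|$. Since $F$ is linear in the Hessian, Taylor's theorem and \eqref{eq_small} yield
\begin{equation}
\big|F(\tilde T)+1\mp\eps^2\Lin\varphi\big|\leq C\eps^4\frac{|\nabla\varphi|}{\rho}\left(\frac{|\nabla\varphi|}{\rho}+|D^2\varphi|\right)\leq C\Lambda^{-1}\eps^2\frac{|\nabla\varphi|}{\rho}.
\end{equation}
On the other hand, using $\Psi''\leq0$ and $\Lin T=-1$, we see that
\begin{equation}
C\Lambda^9\rho^{-2}\geq-\Lin\varphi\geq c\Lambda^9\Psi'(\psi)\rho^{-2}+\varphi_0'\geq c\frac{|\nabla\varphi|}{\rho}.
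\end{equation}
Thus, for large $\Lambda$ the lag is comparable to $-\eps^2\rho^{-1}\Lin\varphi$, and (b) follows.
\end{proof}

\subsection{Definition of the barrier}
We first extend the function $\max\{\rho,r_\sharp\}$ to space-time. Let $m$ be a smooth nondecreasing function with $m=1$ on $[0,2]$ and $m(s)=s$ for $s\geq3$. Let $\chi_1$ be a space-time cutoff function, depending only on $\M$, which equals $1$ near $\Sing$ and is supported in a small neighborhood of $\Sing$ on which $|\nabla T(x)|$ is defined. Put
\begin{equation}
\ell:=\chi_1\,r_\sharp\, m\big(|\nabla T|/r_\sharp\big)+1-\chi_1.
\end{equation}
This is a smooth function on $\R^{n+1}\times[0,\infty)$, which is comparable to $\max\{\rho,r_\sharp\}$ on $\widetilde\M$ and satisfies
\begin{equation}\label{eq_ell}
r_\sharp\leq\ell\leq C,\qquad|\nabla\ell|+|\partial_t\ell|\leq C,\qquad|D^2\ell|\leq C/r_\sharp.
\end{equation}
We define a width and a height by
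\begin{equation}
w:=\delta\,\frac{\ell}{r_\sharp}=\Lambda^{-5}\ell,\qquad\sigma:=\Lambda^{-19/2}\Big(\frac{r_\sharp}{\ell}\Big)^{7/2}.
\end{equation}
Next, with $\chi_\sharp:=\chi(\rho/r_\sharp)$, we consider the following functions on $\widetilde\M$:
\begin{equation}
k:=\eps^2(1-\chi_0)h-\delta\chi_\sharp,\qquad a:=(1-\chi_\sharp)|\tilde A|^2,\qquad b:=(1-\chi_\sharp)\tr\tilde A^3.
\end{equation}
The first term in $k$ completes the outward push by $\eps^2h$. The second one pushes inwards by $\delta$ in the surgery region, and thereby removes all parts that are thinner than $\delta$.

Let $d(\cdot,t)$ be the signed distance to $\tilde M_t$, positive in $\widetilde\K$, with $d=-\infty$ after extinction. We call $\{|d|<2w\}$ the \emph{band}, and we call the nearest points on $\tilde M_t$ \emph{foot points}. In the band we have $|d|\leq C\Lambda^{-5}\max\{\rho,r_\sharp\}$, where $\rho$ is evaluated at any foot point. Hence, by Lemma \ref{lem_shift}(a), if some foot point satisfies $\rho\geq r_\sharp/2$, then it is the only one, and both it and $d$ depend smoothly on $(x,t)$. At foot points with $\rho\leq r_\sharp$ we have $k=-\delta$ and $a=b=0$. Therefore, evaluating at foot points extends $k$, $a$ and $b$ to the band. There we set
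\begin{equation}
z:=d+k,\qquad\xi:=z/\eps,\qquad\zeta:=\chi(4|z|/w),
\end{equation}
and
\begin{equation}
U_0:=\zeta\,\big(q(\xi)+\eps^2a\,p_2(\xi)+\eps^3b\,p_3(\xi)\big)+(1-\zeta)\sgn z.
\end{equation}
Since $|k|\leq w$, we have $U_0=\sgn d$ for $|d|\geq\frac32w$, and we use this formula to define $U_0$ outside the band. Our barrier is
\begin{equation}
U:=U_0+\sigma.
\end{equation}

\subsection{The supersolution property}
An \emph{upper support} for a function at $(x_0,t_0)$ is a smooth function that agrees with it at $(x_0,t_0)$, and lies above it at all nearby points with $t\leq t_0$.

\begin{theorem}[hybrid barrier]\label{thm_barrier}
If $\Lambda=\Lambda(\M)$ is large enough, then for every admissible $h$ and all small $\eps$ the function $U$ is lower semicontinuous, and at every point $(x_0,t_0)$ with $t_0>0$ it has an upper support $\bar U$ with $P[\bar U](x_0,t_0)>0$.
\end{theorem}

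\begin{proof}
We will show that $U_0$ is lower semicontinuous and has an upper support $\bar U_0$, such that at $(x_0,t_0)$ we have
\begin{equation}\label{eq_goal}
P[\bar U_0]\geq c\Lambda^{1/2}\sigma q'-C\Lambda^{-1/2}\sigma.
\end{equation}
Here $q$ and $q'$ are evaluated at $\xi$, and we set $\xi=\pm\infty$ outside the band. This suffices. Indeed, since $|U_0-q|+\sigma\leq\Lambda^{-1}$, we have $f(U_0+\sigma)-f(U_0)\geq(4-6q'-C\Lambda^{-1})\sigma$. Moreover, $\eps^2|\partial_t\sigma-\Delta\sigma|\leq C\Lambda^{-12}\sigma$ by \eqref{eq_ell}. Hence, for large $\Lambda$ we get
\begin{equation}
P[\bar U_0+\sigma]\geq\big(4+(c\Lambda^{1/2}-6)q'-C\Lambda^{-1/2}\big)\sigma\geq\sigma.
\end{equation}

Since $\widetilde\M$ is closed, $|d|$ is lower semicontinuous, and the sign of $d$ is locally constant off $\widetilde\M$. Thus, near any point outside the band $U_0$ is identically $1$ or $-1$, and \eqref{eq_goal} is clear. For points in the band we distinguish two cases.\\

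\emph{Case 1: The foot point satisfies $\rho\geq r_\sharp$.} Then $U_0$ is smooth near $(x_0,t_0)$, and we take $\bar U_0=U_0$. Note that $\ell$ is comparable to $\rho$. Let $\beta$ be a bound for $k$ and its first few derivatives, measured at scale $\rho$. In the high curvature region we can take $\beta=C\delta$ if $\rho\leq2r_\sharp$, and $\beta=0$ otherwise. In the low curvature region we have $\beta=O_h(\eps^2)$.

Denoting by $\lambda_i$ the principal curvatures at the foot point, we have
\begin{equation}\label{eq_dist}
(\partial_t-\Delta)d=-\tilde V+\sum_i\frac{\lambda_i}{1-\lambda_id}=\mu+\sum_i\frac{\lambda_i^2\,d}{1-\lambda_id}.
\end{equation}
Since $k$ is constant along normal lines, we have $\langle\nabla k,\nabla d\rangle=0$, and $(\partial_t-\Delta)k$ differs from its intrinsic counterpart on $\widetilde\M$ by $O(\beta|d|\rho^{-3})$. Hence, setting
\begin{equation}
g:=\mu+(\partial_t-\Delta_{\tilde M_t}-|\tilde A|^2)k,
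\end{equation}
and substituting $d=z-k$, we obtain
\begin{align}
|\nabla z|^2&=1+O(\beta^2\rho^{-2}),\\
(\partial_t-\Delta)z&=g+|\tilde A|^2z+(\tr\tilde A^3)z^2+O\big(\beta(|z|+\beta)\rho^{-3}+|z|^3\rho^{-4}\big).
\end{align}
Let $W:=q(\xi)+\eps^2ap_2(\xi)+\eps^3bp_3(\xi)$. Using that $a$ and $b$ are constant along normal lines as well, and that $q'$, $p_2$ and $p_3$ decay exponentially, we compute
\begin{align}
P[W]={}&\eps q'g+\eps^2|\tilde A|^2\xi q'+\eps^3(\tr\tilde A^3)\xi^2q'\nonumber\\
&+\eps^2a\big(-p_2''+f'(q)p_2\big)+\eps^3b\big(-p_3''+f'(q)p_3\big)+O(\mathcal{E}),
\end{align}
where
\begin{equation}
\mathcal{E}:=\frac{\beta^2}{\rho^2}+\frac{\eps^2\beta}{\rho^3}+\frac{\eps^4}{\rho^4}+\frac{\eps^3|g|}{\rho^2}.
\end{equation}
The quantities $\eps^2(|\tilde A|^2-a)$ and $\eps^3(\tr\tilde A^3-b)$ vanish unless $\rho\leq2r_\sharp$, in which case they are $O(\delta^2\rho^{-2})$. Thus, Lemma \ref{lem_corr} (correctors) gives $P[W]=\eps(g+\kappa\eps^2b)q'+O(\mathcal{E})$. Finally, $U_0$ differs from $W$ only where $|\xi|\geq w/(4\eps)=\Lambda\ell/(4r_\sharp)$. Taking into account \eqref{eq_ell}, we conclude that
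\begin{equation}\label{eq_PU}
P[U_0]=\eps(g+\kappa\eps^2b)\,q'+O\big(\mathcal{E}+e^{-c\Lambda\ell/r_\sharp}\big).
\end{equation}
The exponential term is at most $\Lambda^{-1/2}\sigma$ for large $\Lambda$.

In the high curvature region, by Lemma \ref{lem_shift}(b), the term $\eps\mu$ is comparable to $\Lambda^{-9}(r_\sharp/\rho)^3$. The contribution of $k$ to $\eps g$ is $O(\eps\beta\rho^{-2})=O(\Lambda^{-11}(r_\sharp/\rho)^3)$, and $\eps^3b=O(\Lambda^{-18}(r_\sharp/\rho)^3)$. Hence,
\begin{equation}
\eps(g+\kappa\eps^2b)\geq c\Lambda^{-9}\Big(\frac{r_\sharp}{\rho}\Big)^3\geq c\Lambda^{1/2}\sigma,\qquad
\mathcal{E}\leq C\Lambda^{-10}\Big(\frac{r_\sharp}{\rho}\Big)^4\leq C\Lambda^{-1/2}\sigma.
\end{equation}
In the low curvature region, by Lemma \ref{lem_shift}(c), we have
\begin{equation}
\eps(g+\kappa\eps^2b)=\eps^3(Jh+\kappa\tr A^3)+O_h(\eps^5),\qquad\mathcal{E}=O_h(\eps^4).
\end{equation}
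There $Jh+\kappa\tr A^3$ has a positive lower bound, and $\sigma$ is comparable to $\eps^{7/2}$, with constants depending on $\Lambda$ and $h$. So in both regions \eqref{eq_PU} implies \eqref{eq_goal}.\\

\emph{Case 2: The foot points satisfy $\rho<r_\sharp$.} Then near $(x_0,t_0)$ we have $\ell=r_\sharp$, $w=\delta$ and $\sigma=\Lambda^{-19/2}$. Moreover, $U_0=\hat q(d)$, where
\begin{equation}
\hat q(\delta+z):=\chi(4|z|/\delta)\,q(z/\eps)+\big(1-\chi(4|z|/\delta)\big)\sgn z.
\end{equation}
The function $\hat q$ is smooth and nondecreasing, and it equals $-1$ on $(-\infty,\delta/2]$. In particular, $U_0$ is lower semicontinuous at $(x_0,t_0)$.

By Lemma \ref{lem_shift}(a), and since tangent flows are nonempty at negative times, every point of $\tilde M_{t_0}$ is a limit of points of $\tilde M_t$ as $t\nearrow t_0$. Hence, $d$ is continuous from the past. If $D:=d(x_0,t_0)<\delta/2$, we can therefore take $\bar U_0=-1$. Then \eqref{eq_goal} holds, because $q'\leq Ce^{-\Lambda}$. So we may assume that $\delta/2\leq D<2\delta$.

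\begin{claim}[support for the distance]\label{claim_support}
The function $d$ has an upper support $\bar d$ at $(x_0,t_0)$, which at this point satisfies $|\nabla\bar d|=1$ and $\eps(\partial_t-\Delta)\bar d\geq c\Lambda^{-9}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_support}]
Let $y$ be a foot point, and let $e:=(x_0-y)/D$.

Suppose first that $y$ is regular. Set $\theta:=\min\{D,c\rho\}$, where $c$ is so small that $d$ is smooth near $(y+\theta e,t_0)$ and $|\lambda_i|\theta\leq1/2$. Since $d$ is $1$-Lipschitz in space,
\begin{equation}
\bar d(x,t):=d\big(x-(D-\theta)e,t\big)+D-\theta
\end{equation}
is an upper support. By \eqref{eq_dist} and Lemma \ref{lem_shift}(b) it satisfies $(\partial_t-\Delta)\bar d\geq\mu+c\theta\rho^{-2}$ at $(x_0,t_0)$, and both terms are nonnegative. If $\rho\geq Cr_\flat$, then $\eps\mu\geq c\Lambda^9\eps^3r_\sharp^{-3}=c\Lambda^{-9}$. If $\rho\leq Cr_\flat$, then $\eps\theta\rho^{-2}\geq c\eps\delta r_\flat^{-2}=c\Lambda^{-9}$.

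Suppose now that $y$ is singular, so that $\nabla T(y)=0$. Recall that near $y$ the family $\widetilde\M$ is a reparametrization of $\M$ in time. If we had $\K=\{t\leq T\}$ locally, then $\{T\geq T(y)\}$ would contain a small ball whose boundary passes through $y$ with inward normal $e$. Comparison with the shrinking sphere would give $\partial_eT(y)>0$, which is absurd. Hence, locally $\widetilde\K=\{t\geq\tilde T\}$. Since $\tilde T\geq t_0-C|\cdot-y|^2$, we get $d(y,t)\leq-c\sqrt{t_0-t}$, and thus
\begin{equation}
d(x,t)\leq|x-y|-c\sqrt{t_0-t}
\end{equation}
for $t\leq t_0$ close to $t_0$. Therefore, $\bar d:=|x-y|-S(t_0-t)$ is an upper support for every $S<\infty$. Choosing $S$ large proves the claim.
\end{proof}

Since $\hat q$ is nondecreasing, $\bar U_0:=\hat q(\bar d)$ is an upper support for $U_0$. We have $\eps\hat q'\geq\max\{0,q'-Ce^{-c\Lambda}\}$ and $|\eps^2\hat q''-f(\hat q)|\leq Ce^{-c\Lambda}$. Hence, at $(x_0,t_0)$ we obtain
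\begin{equation}
P[\bar U_0]=\eps^2\hat q'\,(\partial_t-\Delta)\bar d-\eps^2\hat q''+f(\hat q)\geq c\Lambda^{-9}q'-Ce^{-c\Lambda}.
\end{equation}
As $\Lambda^{-9}=\Lambda^{1/2}\sigma$, this gives \eqref{eq_goal} in the last remaining case.
\end{proof}

From now on $\Lambda$ is fixed.

\begin{corollary}[one-sided bound]\label{cor_onesided}
For small $\eps$ we have $u^\eps\leq U$. In particular, $u^\eps<0$ at all points with $d\leq-2w$, and at all points of the band with $z<-C\eps\sigma$.
\end{corollary}

\begin{proof}
We first check that $u^\eps<U$ at $t=0$. There $d=d_0$ and $k=\eps^2h>0$, while $w$ is bounded below independently of $\eps$ and $\sigma$ is comparable to $\eps^{7/2}$. If $|\xi|\geq\eps^{-1/4}$, then $u^\eps-U_0$ is exponentially small, and hence less than $\sigma$. If $|\xi|\leq\eps^{-1/4}$, then
\begin{equation}
u^\eps=q(\xi-\eps h)\leq q(\xi)-\tfrac12\eps hq'(\xi),
\end{equation}
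while the corrector terms in $U_0$ are bounded by $C\eps^{5/4}q'(\xi)$. So $u^\eps<U_0$ in this case.

Now, given $\eta>0$, let $v:=u^\eps-\eta e^{St}(1+|x|^2)$, where $S=S(\eps)$ is so large that $P[v]\leq0$ wherever $|v|\leq2$. Suppose that $v\geq U$ somewhere. Since $U$ is bounded and lower semicontinuous, there is a first time $t_0>0$ at which this happens, say at $x_0$. Let $\bar U$ be the upper support from Theorem \ref{thm_barrier} (hybrid barrier). Then $v<\bar U$ at all nearby points with $t<t_0$, and $v\geq\bar U$ at $(x_0,t_0)$. Hence, $v$ touches $\bar U$ from below at $(x_0,t_0)$, which gives the contradiction $0\geq P[v]\geq P[\bar U]>0$. Letting $\eta\to0$, we get $u^\eps\leq U$.

Finally, since $p_2(0)=p_3(0)=0$, and since $\eps^2a$ and $\eps^3b$ are small, we have $U_0\leq-c\min\{1,|\xi|\}$ for $\xi\leq0$. This gives the last assertion.
\end{proof}

The construction is symmetric under replacing $u^\eps$ by $-u^\eps$, and $\K$ by the closure of its complement (with $d=+\infty$ after extinction). This changes the signs of $\nu$, $A$ and $h_\ast$, and leaves $\rho$ and $\psi$ unchanged. Thus, Corollary \ref{cor_onesided} also provides a bound from the other side.

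\bigskip

\section{Distance to level set flow}

We are now ready to prove the two theorems from the introduction. Since $\Lambda$ depends only on $\M$, it will be absorbed into the constants.

\begin{proof}[Proof of Theorem \ref{thm_main} (quadratic convergence through singularities)]
We apply the previous section with $h=h^+$. Let $\mathcal{U}$ be the union of the space-time balls $B(X,Ce_\eps(X))$ over all $X\in\M$. We claim that, for $C$ large enough,
\begin{equation}\label{eq_sign}
u^\eps<0\;\textrm{ outside }\K\cup\mathcal{U},\qquad u^\eps>0\;\textrm{ on }\K\setminus\mathcal{U}.
\end{equation}
By symmetry it is enough to prove the first statement. So suppose that $(x,t)\notin\K$ and $u^\eps(x,t)\geq0$. If $(x,t)\in\widetilde\K$, then $(x,t)\in\mathcal{U}$ by \eqref{eq_tau}. Otherwise $d(x,t)<0$. By Corollary \ref{cor_onesided} (one-sided bound) the point then lies in the band, and any foot point $y$ satisfies
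\begin{equation}
|x-y|\leq k+C\eps\sigma.
\end{equation}
If $y$ is in the low curvature region, then $|x-y|\leq C\eps^2$, and so $(x,t)\in\mathcal{U}$, again by \eqref{eq_tau}. If $y$ is in the high curvature region, then $k\leq0$. Moreover, $\rho\geq r_\sharp$ at $y$, since otherwise $k=-\delta<-C\eps\sigma$. Hence, $|x-y|\leq C\eps\sigma\leq\min\{\rho,C\eps^2/\rho\}$, which implies
\begin{equation}
|\tilde T(x)-t|=|\tilde T(x)-\tilde T(y)|\leq C\rho|x-y|\leq C\eps^2.
\end{equation}
Together with \eqref{eq_tau}, this shows that $(x,t)$ lies within distance $Ce_\eps(X)$ of $X=(x,T(x))$. We have thus established \eqref{eq_sign}, and in particular part (a).

For part (b), note that $\M$ is a compact $C^{1,1}$ hypersurface in space-time by Proposition \ref{prop_basic} (basic properties). Moreover, $e_\eps$ is comparable to $\eps^2\log(2+1/(\rho+\eps))$ and $\rho$ is Lipschitz, so $e_\eps$ changes at most by a bounded factor over distances less than $\eps$. Given $X\in\M$, consider the segment of length $C'e_\eps(X)$ centered at $X$, which points in the time direction if $X\in\N$ and in the direction of $\nu$ otherwise. These segments are uniformly transverse to $\M$. Hence, for $C'$ large their endpoints lie outside $\mathcal{U}$ and on opposite sides of $\M$. By \eqref{eq_sign} each segment contains a zero of $u^\eps$.

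Finally, if $t$ is a regular time, then $\M$ is a smooth flow on a time interval around $t$. So for small $\eps$ the time slice of $\mathcal{U}$ at $t$ lies in the $C(K_0,t)\eps^2$-neighborhood of $M_t$. Applying \eqref{eq_sign} once more, and using the normal segments of $M_t$, we obtain \eqref{eq_slices}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_error} (leading error term)]
The function $h_\ast$ is provided by Proposition \ref{prop_hstar} (Jacobi equation through singularities). Given $\eta>0$, consider
\begin{equation}
h_1:=h_\ast+\eta h^\sharp,\qquad h_2:=h^+.
\end{equation}
Both functions satisfy Definition \ref{def_adm}(a). Moreover, $h_1-h_2\to+\infty$ at $\Sing$, since $h^\sharp$ grows faster than $|H|\log|H|$. In particular, $\{|h_1-h_2|\leq1\}$ is a compact subset of $\Mreg$.

Let $m_\theta:\R^2\to\R$ be the convolution of the function $\min$ with a radial mollifier at scale $\theta>0$. Then $m_\theta$ is concave, satisfies $m_\theta\leq\min$, and agrees with $\min$ where the arguments differ by at least $2\theta$. Its partial derivatives are nonnegative and add up to $1$, and $|m_\theta-s_1\partial_1m_\theta-s_2\partial_2m_\theta|\leq C\theta$. Hence, $h:=m_\theta(h_1,h_2)$ satisfies
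\begin{equation}
Jh\geq\partial_1m_\theta\,Jh_1+\partial_2m_\theta\,Jh_2-C\theta|A|^2,
\end{equation}
where the last term is only present on $\{|h_1-h_2|\leq2\theta\}$. Since $h=h^+$ near $\Sing$, it follows that $h$ is admissible for small $\theta$.

Now fix a compact subset of $\Mreg$, and let $s_0>0$ be much smaller than the minimum of $\rho$ on it. For $(y,t)$ in this subset and $|s|<s_0$, Lemma \ref{lem_shift}(c) shows that at the point $(y-s\nu,t)$ we have $d=-s+O_h(\eps^2)$, and, if this point lies in the band,
\begin{equation}
z=-s+\eps^2h(y,t)+O_h(\eps^4),\qquad \eps\sigma=O(\eps^{9/2}).
\end{equation}
Since $h\leq h_\ast+\eta h^\sharp$, Corollary \ref{cor_onesided} (one-sided bound) gives, for small $\eps$,
\begin{equation}
u^\eps(y-s\nu,t)<0\qquad\textrm{whenever }\;\eps^2(h_\ast+2\eta h^\sharp)(y,t)\leq s<s_0.
\end{equation}
By symmetry, we also have
\begin{equation}
u^\eps(y-s\nu,t)>0\qquad\textrm{whenever }\;-s_0<s\leq\eps^2(h_\ast-2\eta h^\sharp)(y,t).
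\end{equation}
Since $h^\sharp$ is bounded on the compact subset and $\eta>0$ was arbitrary, the theorem follows.
\end{proof}

\bigskip

\end{document}
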